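\documentclass[letterpaper,11pt]{article}
\usepackage{amsthm,amssymb,amsmath,algorithm,algorithmic,fullpage}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{obs}[thm]{Observation}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{fact}[thm]{Fact}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\eps}{\varepsilon}
\newcommand{\E}{\mathbf{E}}
\newcommand{\OPT}{\operatorname{OPT}}
\newcommand{\poly}{\operatorname{poly}}
\newcommand{\polylog}{\operatorname{polylog}}
\newcommand{\Fit}{\operatorname{FitTree}}
\newcommand{\Refine}{\operatorname{Refine}}
\newcommand{\Stab}{\operatorname{Stabilize}}
\newcommand{\Dense}{\operatorname{DenseFit}}

\begin{document}
\title{An Approximation Scheme for Learning Trees from Quartet Comparisons with an Almost Optimal Query Complexity}
\author{Claude}
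\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider learning a tree from comparisons that may be wrong in arbitrary ways, and we settle the approximability of the underlying problem, minimum quartet inconsistency.

There are $n$ elements, and for any four of them we may ask how they divide into two pairs. We want the binary tree that contradicts the fewest of the $\binom n4$ answers. The best polynomial time approximation ratio previously known to us is $O(n^2)$, with all the answers given for free.

We give a randomized $(1+\eps)$-approximation that asks only $n\poly(\log n,\eps^{-1})$ questions and runs in time $2^{\poly(1/\eps)}\,n\polylog n$. Any finite ratio requires $\Omega(n\log n)$ questions, and $\Omega(n^3)$ if they are chosen non-adaptively.

The same algorithm gives approximation schemes for hierarchical clustering from triplet comparisons and for the median of a collection of trees under the quartet distance. Ranking from pairwise preferences is a special case.
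\end{abstract}

\section{Introduction}

This paper is about learning a tree from relative comparisons, with no assumption on their errors. We show that an almost optimal tree can be found from a near-linear number of comparisons, in near-linear time.

We are given a set $V$ of $n$ elements, such as species or documents. A query names four elements $a,b,c,d$, and the answer is one of the pairings $ab|cd$, $ac|bd$, $ad|bc$. A binary tree with leaf set $V$ predicts an answer to every query, and its loss is the number of wrong predictions among all $\binom n4$. The answers need not be consistent with any tree. We want a loss of at most $1+\eps$ times that of the best tree, and we want few queries.

For linear orders the corresponding question is well understood. With all pairwise preferences in hand it is the minimum feedback arc-set problem in tournaments, which has a PTAS due to Kenyon-Mathieu and Schudy \cite{KS}. Ailon \cite{Ailon} showed that $n\poly(\log n,\eps^{-1})$ adaptively chosen preferences suffice for a relative regret of $\eps$. Ailon, Begleiter and Ezra \cite{ABE} improved this bound, and Baweja, Jia and Woodruff \cite{BJW} developed the method into a polynomial time streaming scheme. Karpinski and Schudy \cite{KaS} extended the PTAS to other ranking constraints. A linear order is a tree of a special shape, with all the elements hanging from one path, and these results rely on that shape.

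For general trees even the optimization problem has remained open. It is called \emph{minimum quartet inconsistency} (MQI), and it is NP-hard \cite{Berry}. Jiang, Kearney and Li \cite{JKL} gave a PTAS for maximizing the number of correct predictions. This yields an additive error of $\eps n^4$, which says nothing when the data are fairly reliable. For minimization they obtained the ratio $O(n^2)$ and asked for a better one \cite{JKLopen}. Exact algorithms are known for instances with few errors \cite{GN,WYL}, but we know of no constant factor approximation. The rooted version, dense rooted triplet inconsistency \cite{BGJ,GM}, is in the same position.

Our main result, Theorem~\ref{thm:main}, is a $(1+\eps)$-approximation for MQI with
\[
n\poly(\log n,\eps^{-1})\ \text{ queries}\qquad\text{and}\qquad 2^{\poly(1/\eps)}\,n\polylog n\ \text{ expected time.}
\]
For fixed $\eps$ both bounds are optimal up to logarithmic factors. The theorem allows random answers. It therefore also covers the quartet median of a collection of trees, which is the objective behind the species tree method ASTRAL \cite{ASTRAL}. The minimization form of that problem is NP-hard and was known to have a $2$-approximation \cite{LS}. We have not optimized the polynomials, whose degrees are large.

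Our setting differs from that of earlier query efficient tree learning. The $O(n\log n)$-query algorithms of \cite{BT,EK} assume a true tree whose answers are correct or corrupted independently at random. Here the errors may be systematic. We do need every quartet to be available for querying. If only some are, then deciding whether the optimum is zero is already NP-complete \cite{Steel}.

The outline of the algorithm comes from \cite{KS}: improve the current solution by moving single elements, cut it at a random place, and recurse until the cost of a piece is comparable to its volume. Estimating the moves by sampling is from \cite{Ailon}, and making them simultaneously is from \cite{BJW}. Cutting at a random pivot follows the QuickSort algorithm of \cite{ACN}.

Three difficulties arise for trees. First, the pieces of a cut tree still interact with what lies outside them. We summarize the outside by at most two weighted leaves. Second, the analysis must compare a position in the current solution with a position in the optimum. Rankings share the positions $1,\dots,n$, but two trees have no common coordinates. Our key lemma transfers positions from one tree to the other through a small random sample on which they agree. Third, there is no constant factor solution to start from. We show that one pass turns \emph{any} tree of cost $c$ into one of expected cost about $\OPT+O(\eps c)$, and we iterate as in \cite{ABE}.

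\section{Notation and Basic Lemmata}

\subsection{The Learning Problem}

A \emph{tree on $U$} is an unrooted tree whose leaves are the elements of $U$ and whose other vertices have degree three. For $R\subseteq U$, the tree $T|R$ is obtained by keeping the paths between elements of $R$ and suppressing vertices of degree two. A \emph{quartet} is a set of four elements and a \emph{triple} is a set of three. The three trees on a quartet are its three pairings. We use one classical fact, which says that a rooted binary tree is determined by its restrictions to triples.

\begin{fact}[see \cite{SS}]\label{fact:det}
Two trees on $U$ that agree on every quartet containing a fixed leaf are equal.
\end{fact}

An \emph{oracle} $W$ assigns to each quartet $Q$ a distribution over the three trees on $Q$. A query to $Q$ returns an independent sample $W(Q)$. The cost of a tree is $\sum_Q\Pr[W(Q)\ne T|Q]$. MQI is the case of deterministic answers. The following limits are proven in Appendix~\ref{app:lower}.

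\begin{prop}\label{prop:lower}
An algorithm that achieves a finite approximation ratio for MQI with probability $2/3$ needs $\Omega(n\log n)$ queries. If it chooses all its queries before seeing any answer, it needs $\Omega(n^3)$.
\end{prop}

Logarithms are to base two, and all constants hidden by $O(\cdot)$ are absolute.

\subsection{Instances with Anchors}

Our recursion needs a slightly more general problem.

\begin{defn}\label{def:inst}
An \emph{instance} has a set $B$ of $m$ \emph{free} leaves, $k\in\{0,1,2\}$ further leaves $h_1,\dots,h_k$ called \emph{anchors}, and an oracle $W$ on the quartets of $U=B\cup\{h_1,\dots,h_k\}$. A free leaf $u$ has weight $\omega(u)=1$. Anchor $h_j$ has a positive integer weight $\omega(h_j)=w_j\ge m/10$. The weight of a set is $\omega(S)=\prod_{u\in S}\omega(u)$, and the cost of a tree on $U$ is
\[
C(T)=\sum_Q\omega(Q)\Pr[W(Q)\ne T|Q].
\]
The minimum cost is $\OPT$. The \emph{mass} of the instance is $N=\sum_{u\in U}\omega(u)$. The instance is \emph{trivial} if $|U|\le3$, in which case it has only one tree.
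\end{defn}

Every cost is at most $N^4$. A \emph{random triple} or \emph{random quartet} is drawn with probability proportional to its weight. The natural unit of cost per free leaf is
\[
\lambda=m^{3-k}w_1\cdots w_k .
\]

\begin{obs}\label{obs:count}
In a nontrivial instance:
\begin{enumerate}
\item[(i)] The triples have total weight $O(\lambda)$, and the quartets have total weight $\Theta(m\lambda)$.
\item[(ii)] The triples containing a given free leaf have total weight $O(\lambda/m)$. So do the quartets containing two given free leaves.
\end{enumerate}
\end{obs}
\begin{proof}
Classify the sets by the anchors they contain, and bound the number of choices for each unspecified free leaf by $m$. The class with all the anchors gives the stated bounds. Omitting $h_j$ multiplies the bound by $m/w_j\le10$. The lower bound in (i) holds because $\binom m{4-k}=\Omega(m^{4-k})$ for $m\ge4-k$.
\end{proof}

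Let $d(T,T')$ be the total weight of the quartets on which $T$ and $T'$ differ. On such a quartet every answer contradicts one of the two trees, so
\begin{equation}\label{eq:tri}
d(T,T')\le C(T)+C(T').
\end{equation}

\subsection{Positions and Moves}

The three paths between the leaves of a triple $\tau$ meet at one vertex, the \emph{median} of $\tau$. Three \emph{branches} leave the median, one for each element of $\tau$. For an edge $e$ of $T$, let $T_e(\tau)\in\tau$ be the element whose branch contains $e$. To \emph{attach} a leaf to $e$ is to subdivide $e$ and join the leaf to the new vertex. A leaf attached to $e$ is paired with $T_e(\tau)$ in the quartet that it forms with $\tau$.

For a free leaf $x$, the cost of position $e$ is
\[
c_x(T,e)=\sum_{\tau\subseteq U\setminus\{x\}}\omega(\tau)\Pr\bigl[W(\tau\cup\{x\})\text{ does not pair $x$ with }T_e(\tau)\bigr].
\]
We write $c_x(T)$ for its value at the edge incident to $x$. Then $\sum_x c_x(T)\le4C(T)$. For edges $e$ of $T$ and $e'$ of $T'$, let $\Delta(e,e')$ be the total weight of the triples with $T_e(\tau)\ne T'_{e'}(\tau)$. For every $x$,
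\begin{equation}\label{eq:lip}
|c_x(T,e)-c_x(T',e')|\le\Delta(e,e').
\end{equation}

To \emph{move} a set $M\subseteq B$ to edges $(g_x)_{x\in M}$, attach a new copy of each $x\in M$ to $g_x$, in any order along a shared edge, and then remove the old copies.

\begin{lem}\label{lem:move}
Let $T'$ be the result of this move. Then $T'$ agrees with $T$ on $U\setminus M$. For each $x\in M$ and each triple $\tau\subseteq U\setminus M$, it pairs $x$ with $T_{g_x}(\tau)$. Moreover,
\[
C(T')-C(T)\le\sum_{x\in M}\bigl(c_x(T,g_x)-c_x(T)\bigr)+O(|M|^2\lambda/m).
\]
\end{lem}
\begin{proof}
The first two claims hold by construction. Hence a quartet with at most one leaf in $M$ contributes equally to the left side and to the sum. The remaining quartets have total weight $O(|M|^2\lambda/m)$ by Observation~\ref{obs:count}, and each affects at most four terms of the sum.
\end{proof}

\subsection{Splitting an Instance}

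A \emph{pivot} of a nontrivial instance is a triple $P$ that contains all the anchors. A \emph{random pivot} is uniformly distributed among these. Given a tree $T$, the branches at the median of $P$ partition $U$ into sets $U_u$, $u\in P$. We call this partition the \emph{split} of $T$ at $P$. A tree \emph{respects} the split if its own split at $P$ is the same.

Each $u\in P$ defines a \emph{child} $I_u$. Its leaves are those of $U_u$, together with a new anchor of weight $\sum_{v\notin U_u}\omega(v)$. To answer a query that contains the new anchor, draw $v\notin U_u$ with probability proportional to $\omega(v)$ and put the query to $W$ with $v$ in the anchor's place. Other queries go to $W$ unchanged. A tree $T'$ that respects the split induces a tree $T'_u$ for $I_u$, in which the median becomes the new anchor. Conversely, any three trees for the children can be glued at their new anchors.

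\begin{lem}\label{lem:glue}
There is a number $D\ge0$, depending only on the instance and the split, such that every tree $T'$ respecting the split has $C(T')=D+\sum_{u\in P}C_{I_u}(T'_u)$.
\end{lem}
\begin{proof}
A quartet with at most two leaves in each branch has exactly two in some branch. Those two are paired, so its cost is determined by the split. Any other quartet has at least three leaves in a unique branch $U_u$. If it has four, it is a quartet of $I_u$. For a triple $\tau\subseteq U_u$, the quartets $\tau\cup\{v\}$ with $v\notin U_u$ together have the same weight and cost as the quartet of $I_u$ formed by $\tau$ and the new anchor.
\end{proof}

Call a branch \emph{heavy} if it has more than $0.9m$ free leaves. A pivot is \emph{balanced} for $T$ if no branch is heavy, with one exception: when $k=2$, the branch of the free element of $P$ may be heavy.

\begin{lem}\label{lem:balance}
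A random pivot is balanced with probability at least $0.7$. For a balanced pivot, the children are instances in the sense of Definition~\ref{def:inst}, of mass $N$.
\end{lem}
\begin{proof}
Let $P=\{u,a,b\}$ with $b$ free. Condition on $a$ and root $T$ at $a$. The subtrees with more than $0.9m$ free leaves are nested. If $U_u$ is heavy, then $b$ lies outside the smallest of them. Fewer than $m/10$ free leaves lie outside it, and $a$ is one of them if it is free. So this event has probability at most $0.1$. A union bound over the three branches proves the first claim, since the exceptional branch is the only one for which no such $b$ exists.

The old anchors lie in different branches, so a child has at most two anchors. Its new anchor has weight at least $m/10$: outside the branch lie either at least $m/10$ free leaves or both old anchors. The mass is preserved by construction.
\end{proof}

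\subsection{Transferring Positions Between Trees}

Let $R\subseteq U$ with $|R|\ge3$. Each edge of $T|R$ stands for a path of $T$. Every edge $e$ of $T$ lies on one such path or in a subtree hanging from its interior. We call the corresponding edge of $T|R$ the \emph{projection} of $e$. A leaf projects where its incident edge does.

Every edge of $T|R$ is the projection of some edge. Projections to nested sets compose. For $\tau\subseteq R$, the value $T_e(\tau)$ is determined by $T|R$ and the projection of $e$. The next lemma is a standard leave-one-out argument.

\begin{lem}\label{lem:net}
Fix a tree $T$, an edge $e$ and a pivot $P$. Let $y_1,\dots,y_{s+1}$ be independent uniform free leaves, and let $R=P\cup\{y_1,\dots,y_s\}$. With probability at least $1-4/(s+1)$, either $y_{s+1}\in R$, or $y_{s+1}$ and $e$ have different projections to $T|R$.
\end{lem}
\begin{proof}
Let $g$ be the projection of $e$ to $T|(R\cup\{y_{s+1}\})$. This tree and $g$ are symmetric functions of the $s+1$ draws. If the event fails, then the value $y_{s+1}$ is drawn only once, and $g$ is one of the three edges at its neighbor. At most four leaves are adjacent to an endpoint of $g$. So at most four of the $s+1$ draws have these two properties, and the claim follows by symmetry.
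\end{proof}

We can now prove the key lemma. Its conclusion holds for all edges at once.

\begin{lem}\label{lem:transfer}
Let $0<\eta\le1/2$ and $d(T,T')\le2\eta^{12}m\lambda$. With probability $1-O(\eta)$ over a random pivot $P$, every edge $e$ of $T$ has an edge $e'$ of $T'$ such that
\[
T'_{e'}(P)=T_e(P)\qquad\text{and}\qquad\Delta(e,e')=O(\eta\lambda).
\]
\end{lem}
\begin{proof}
Let $s=\lceil1/\eta\rceil$ and draw $R$ as in Lemma~\ref{lem:net}. Independently draw a random triple $\tau$, and put $R^+=R\cup\tau$.

\emph{Case 1: $k\le1$, or $k=2$ and $\min(w_1,w_2)\le\eta^{-6}m$.} Call a quartet a \emph{witness} if the trees differ on it and, when $k\ge1$, it contains a fixed heaviest anchor. By Fact~\ref{fact:det}, if $T|R^+\ne T'|R^+$ then $R^+$ contains a witness.

The witnesses containing all the anchors number at most $2\eta^{12}m\lambda/(w_1\cdots w_k)=2\eta^{12}m^{4-k}$. Other witnesses exist only for $k=2$, and they number at most $2\eta^{12}m^2\min(w_1,w_2)\le2\eta^6m^3$. So for each $j$ there are $O(\eta^6m^j)$ witnesses with $j$ free leaves.

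Condition on which anchors lie in $\tau$. The free leaves of $R^+$ come from at most $s+6$ draws, and any $j\le4$ of these take $j$ specified distinct values with probability $O(m^{-j})$. Therefore
\begin{equation}\label{eq:agree}
\Pr[T|R^+\ne T'|R^+]=O(s^4\eta^6)=O(\eta^2).
\end{equation}
By Markov's inequality, for all but an $O(\eta)$ fraction of the pivots this probability is at most $\eta$ conditioned on $P$. Fix such a pivot and an edge $e$.

Whenever $T|R=T'|R$, let $\bar e$ be the projection of $e$ to this common tree, and choose an edge $e'(R)$ of $T'$ with the same projection. Since $P\subseteq R$, we have $T'_{e'(R)}(P)=T_e(P)$. Suppose in addition that $T|R^+=T'|R^+$ and that no leaf of $\tau\setminus R$ projects to $\bar e$. Then only one edge of $T|R^+$ projects to $\bar e$. Both $e$ and $e'(R)$ project to that edge, so $T_e(\tau)=T'_{e'(R)}(\tau)$.

The set $R$ contains all the anchors, and each free leaf of $\tau$ is uniform and independent of $R$. Lemma~\ref{lem:net} therefore gives
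\[
\Pr\bigl[T|R=T'|R\ \text{ and }\ T_e(\tau)\ne T'_{e'(R)}(\tau)\bigr]\le\eta+\frac{12}{s+1}\le13\eta .
\]
Also $\Pr[T|R=T'|R]\ge1-\eta\ge1/2$. So for some $R$, the edges $e$ and $e'(R)$ differ on at most a $26\eta$ fraction of the triples by weight. By Observation~\ref{obs:count} this weight is $O(\eta\lambda)$.

\emph{Case 2: $k=2$ and $\min(w_1,w_2)>\eta^{-6}m$.} The triples that miss an anchor have total weight $O(m^2\max(w_1,w_2))=O(\eta^6\lambda)$. So we only need to control the triples $\{h_1,h_2,y\}$, of which $P$ is one.

Fix a linear order on $B$. In $T$, replace each subtree hanging from the path between $h_1$ and $h_2$ by the rooted caterpillar that lists the same leaves in that order. Call the result $\bar T$, and define $\bar T'$ in the same way. Every edge of $T$ has an edge of $\bar T$ with the same values on all triples $\{h_1,h_2,y\}$, and conversely. The same holds for $T'$ and $\bar T'$.

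The restriction $\bar T|R^+$ is determined by which leaves of $R^+$ hang together and by the order of these groups along the path. Hence it is determined by the restrictions of $T$ to the quartets $\{h_1,h_2,y,z\}\subseteq R^+$. The trees $T$ and $T'$ differ on at most $2\eta^{12}m^2$ quartets of this form. So (\ref{eq:agree}) holds for $\bar T$ and $\bar T'$, and the rest of Case 1 applies to them. Passing back to $T$ and $T'$ adds $O(\eta^6\lambda)$ to $\Delta$.
\end{proof}

\section{A Query Efficient Approximation Scheme}

Our main theorem is the following. The problem of the introduction is the case $k=0$, $m=N=n$.

\begin{thm}\label{thm:main}
There is a randomized algorithm that, given $\eps,\delta\in(0,1)$ and an instance with $m$ free leaves and mass $N$, returns a tree $T$ with
\[
\E[C(T)]\le(1+\eps)\OPT+\delta .
\]
It makes $m\poly(\log(N/\delta),\eps^{-1})$ queries, and its expected running time is $2^{\poly(1/\eps)}\,m\polylog(N/\delta)$.
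\end{thm}

We assume that the instance is nontrivial and that $\eps$ is below a small absolute constant. We prove the bound with $O(\eps)$ in place of $\eps$, which suffices after rescaling.

\subsection{The Algorithm}

The procedure $\Fit$ repeatedly applies a recursive procedure $\Refine$ to its current tree. Its subroutines $\Stab$ and $\Dense$ are described in Sections~\ref{sec:stab} and~\ref{sec:dense}. The parameters $N$, $\eps$, $\delta$ and $\eta_0=\eps/\log N\le\eps/2$ are global, while $m$ and $\lambda$ refer to the current instance.

\begin{algorithm}[h]
\caption{$\Fit(I,\eps,\delta)$}
\begin{algorithmic}[1]
\STATE $T\leftarrow$ any tree for $I$
\STATE repeat $\lceil\log(2N^4/\delta)\rceil$ times: $T\leftarrow\Refine(I,T)$
\RETURN $T$
\end{algorithmic}
\end{algorithm}

\begin{algorithm}[h]
\caption{$\Refine(I,T)$}
\begin{algorithmic}[1]
\STATE if $I$ is trivial, return $T$
\STATE $\hat\beta\leftarrow$ a nonnegative estimate of $\beta=C(T)/(m\lambda)$ with tolerance $\eta_0^{12}$ \label{line:est}
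\STATE $\eta\leftarrow(\hat\beta+2\eta_0^{12})^{1/12}$
\STATE if $\eta>\eps$, return $\Dense(I,\eps^{13})$ \label{line:dense}
\STATE $T\leftarrow\Stab(I,T,\eta)$
\STATE draw random pivots $P$ until one is balanced for $T$, and split $T$ at $P$
\RETURN the tree obtained by gluing $\Refine(I_u,T_u)$, $u\in P$
\end{algorithmic}
\end{algorithm}

Line~\ref{line:est} and $\Stab$ estimate weighted sums by querying random quartets. An estimate is \emph{accurate} if it is within its tolerance. By Hoeffding's inequality, $O(\alpha^{-2}\log(N/\delta))$ samples achieve a tolerance of $\alpha$ times the total weight, except with probability $\delta/(\kappa N^7)$, where $\kappa$ is a large constant. We always use enough samples for this guarantee. Note that $\eta\ge\eta_0$ always holds, and that an accurate $\hat\beta$ gives
\begin{equation}\label{eq:eta}
\beta\le\eta^{12}\le\beta+3\eta_0^{12}.
\end{equation}

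\subsection{One Round of Local Improvement}\label{sec:stab}

The procedure $\Stab(I,T,\eta)$ treats all free leaves in parallel. For each $x$ it draws $O(\eta^{-2}\log(N/\delta))$ random triples $\tau$ and queries $\tau\cup\{x\}$. A triple containing $x$ contributes zero. The answers give estimates $\hat c_x(e)$ of $c_x(T,e)$ for all edges $e$, with tolerance $\eta\lambda$.

Let $g_x$ minimize $\hat c_x$. Let $M$ be the set of leaves $x$ for which $\hat c_x(g_x)$ is at least $3\eta\lambda$ below the estimate for the edge incident to $x$. The procedure moves $M$ to $(g_x)_{x\in M}$ and returns the resulting tree $T'$.

\begin{lem}\label{lem:stab}
Suppose that $\eta\le\eps$, that $C(T)\le\eta^{12}m\lambda$, and that the estimates are accurate. Then $C(T')\le C(T)$, and
\begin{equation}\label{eq:stable}
c_x(T')\le c_x(T',e)+O(\eta\lambda)\qquad\text{for all free $x$ and all edges $e$ of $T'$.}
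\end{equation}
\end{lem}
\begin{proof}
Each $x\in M$ has $c_x(T)-c_x(T,g_x)\ge\eta\lambda$. Hence $|M|\eta\lambda\le4C(T)$, that is, $|M|\le4\eta^{11}m$. Lemma~\ref{lem:move} gives $C(T')-C(T)\le|M|\lambda(-\eta+O(\eta^{11}))\le0$.

Let $\mu_x=\min_e c_x(T,e)$. The edge of $T$ selected for $x$, namely $g_x$ if $x\in M$ and its own edge otherwise, has cost at most $\mu_x+5\eta\lambda$. If $M$ is empty we are done. Otherwise $m\ge\eta^{-11}/4$, so $|U\setminus M|\ge3$. The triples meeting $M$ have weight $O(|M|\lambda/m)=O(\eta\lambda)$, and therefore $c_x(T')\le\mu_x+O(\eta\lambda)$.

For any edge $e$ of $T'$, take an edge of $T$ with the same projection to the common tree on $U\setminus M$. The two edges differ only on triples meeting $M$. By (\ref{eq:lip}), $c_x(T',e)\ge\mu_x-O(\eta\lambda)$.
\end{proof}

\subsection{Instances of High Cost}\label{sec:dense}

When the current tree is expensive, an additive approximation is enough. We combine the bins of Jiang, Kearney and Li \cite{JKL} with the exhaustive sampling of Goldreich, Goldwasser and Ron \cite{GGR}. We give the proof because we need anchors and a near-linear query bound.

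\begin{lem}\label{lem:dense}
For $0<\xi<1$ there is a procedure $\Dense(I,\xi)$ that returns a tree of expected cost at most $\OPT+O(\xi m\lambda)$. It uses $m\poly(1/\xi)$ queries and $2^{\poly(1/\xi)}m$ operations.
\end{lem}
\begin{proof}
Let $s=\lceil1/\xi\rceil$. A \emph{skeleton} is a tree with between $3$ and $s+3$ leaves, of which $k$ are the anchors and the others are unnamed. An \emph{assignment} maps each free leaf to an edge of the skeleton.

If the free leaves of a quartet $Q$ get distinct edges, then attaching them determines a tree on $Q$, and we charge $Q$ the probability that $W(Q)$ differs from it. Otherwise we charge $Q$ one. The \emph{surrogate cost} is the weighted sum of the charges. Attaching all the free leaves and restricting to $U$ gives a tree whose cost is at most the surrogate cost.

\emph{A good assignment exists.} Let $T^*$ be optimal, fix a pivot, and draw $R$ as in Lemma~\ref{lem:net}. Take $T^*|R$ as the skeleton, with the names of its free leaves erased, and assign each free leaf to its projection. A quartet whose free leaves get distinct edges is charged exactly as in $T^*$. If two free leaves share an edge, then one of them is outside $R$. So by Lemma~\ref{lem:net} the expected number of such pairs is $O(m^2/s)$. By Observation~\ref{obs:count}, some skeleton has an assignment $a_0$ of surrogate cost at most $\OPT+O(\xi m\lambda)$.

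\emph{Candidates.} Partition $B$ into groups $G_1,\dots,G_s$ of size at most $\lceil m/s\rceil$. For each group draw $s^3$ random triples, and query $\tau\cup\{x\}$ for every $x$ in the group and every drawn $\tau$ not containing $x$. Enumerate all skeletons and, separately for each group, all ways of assigning edges to the free leaves in its triples. Each choice defines a candidate assignment, in which $x$ gets the edge that minimizes the observed charge on its own queries. There are $2^{\poly(s)}$ candidates, and they all use the same queries.

For the analysis, obtain $a_i$ from $a_{i-1}$ by reassigning $G_i$ according to this rule, with the sampled leaves placed as in $a_{i-1}$. Then $a_s$ is one of the candidates. The assignment $a_{i-1}$ is independent of the samples and answers for $G_i$. Thus for $x\in G_i$ and each of the $O(s)$ edges, the rescaled observed charge is an unbiased estimate of the weighted charge of the quartets containing $x$, when $x$ alone is moved to that edge.

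By Hoeffding's inequality the largest of these errors has expectation $O(\lambda\sqrt{\log(2s)/s^3})=O(\xi\lambda)$. So reassigning $x$ alone increases the surrogate cost by $O(\xi\lambda)$ in expectation. Reassigning all of $G_i$ together adds a further $O(|G_i|(|G_i|-1)\lambda/m)=O(\xi\lambda|G_i|)$, as in Lemma~\ref{lem:move}. Summing over $i$, the expected surrogate cost of $a_s$ is at most $\OPT+O(\xi m\lambda)$.

\emph{Selection.} Query $\poly(s)$ fresh random quartets. They estimate the surrogate costs of all the candidates with expected maximum error $O(\xi m\lambda)$. Return a tree for the candidate with the smallest estimate.
\end{proof}

\subsection{Analysis of a Random Split}

For a tree $T$ and a pivot $P$, let $\OPT_P$ be the least cost of a tree that respects the split of $T$ at $P$. Committing to the split loses $\OPT_P-\OPT$. We show that this is a small fraction of $C(T)$, however small $C(T)$ may be.

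\begin{lem}\label{lem:split}
Let $\eta\le\eps$, and suppose that $T$ satisfies $C(T)\le\eta^{12}m\lambda$ and (\ref{eq:stable}). For a random balanced pivot,
\[
\E[\OPT_P-\OPT]=O(\eta)\,C(T).
\]
\end{lem}
\begin{proof}
The loss is nonnegative, so by Lemma~\ref{lem:balance} it suffices to consider an unconditioned random pivot. Let $T^*$ be optimal. By (\ref{eq:tri}), $d(T,T^*)\le2C(T)$.

Let $M$ be the set of free leaves $x\notin P$ for which $T$ and $T^*$ differ on $P\cup\{x\}$. These are exactly the leaves that the two splits place in different branches. The trees differ on at most $2C(T)/(w_1\cdots w_k)$ quartets containing all the anchors. Each of these arises from at most four pairs $(P,x)$, and each pivot has probability $O(m^{k-3})$. Hence
\begin{equation}\label{eq:M}
\E|M|=O(C(T)/\lambda)=O(\eta^{12}m).
\end{equation}

Call $P$ \emph{good} if $|M|\le\eta m$ and the conclusion of Lemma~\ref{lem:transfer} holds both from $T$ to $T^*$ and from $T^*$ to $T$. The pivot is good with probability $1-O(\eta)$. The tree $T$ respects its own split, so the loss never exceeds $C(T)$. The other pivots therefore contribute $O(\eta)C(T)$.

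Let $P$ be good and $x\in M$. Transfer the edge incident to $x$ in $T$ to an edge $g_x$ of $T^*$. Transfer the edge incident to $x$ in $T^*$ to an edge $f_x$ of $T$. Applying (\ref{eq:lip}), then (\ref{eq:stable}), then (\ref{eq:lip}) again, we get
\[
c_x(T^*,g_x)\le c_x(T)+O(\eta\lambda)\le c_x(T,f_x)+O(\eta\lambda)\le c_x(T^*)+O(\eta\lambda).
\]
Now move $M$ to $(g_x)_{x\in M}$ in $T^*$. The pivot does not move, and the transfer preserves the value at $P$. So each $x\in M$ lands in the branch that it has in $T$, and the new tree respects the split. By Lemma~\ref{lem:move} its cost exceeds $\OPT$ by at most
\[
O(\eta\lambda|M|)+O(|M|^2\lambda/m)=O(\eta\lambda|M|).
\]
By (\ref{eq:M}), the expectation of this bound is $O(\eta)C(T)$.
\end{proof}

\subsection{Adding Up the Losses}

Consider the recursion tree of one top-level call to $\Refine$, omitting the trivial instances. For a node $X$, let $c_X$ be the cost of the tree passed to $X$. Define its \emph{volume} $v_X=m_X\lambda_X$ and its density $\beta_X=c_X/v_X$.

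\begin{lem}\label{lem:volume}
The recursion has depth $O(\log N)$. For every node $X$, the volumes of $X$ and of all its descendants sum to $O(v_X)$.
\end{lem}
\begin{proof}
A child has at most $0.9$ times as many free leaves as its parent, unless it comes from the exceptional branch. Such a child has one anchor, so its own children are not exceptional. Thus the nodes $Y$ that lie $j$ levels below $X$ have disjoint sets of free leaves, each of size at most $0.9^{\lfloor j/2\rfloor}m_X$. This bounds the depth.

By the proof of Lemma~\ref{lem:glue}, the quartets of such a node $Y$ represent quartets of $X$ of the same total weight. Each of those contains at least two free leaves of $Y$. Observation~\ref{obs:count} gives $v_Y=O(m_Y^2\lambda_X/m_X)$. So level $j$ has total volume $O(0.9^{j/2}v_X)$, and we sum over $j$.
\end{proof}

\begin{lem}\label{lem:pass}
For every tree $T$,
\[
\E[C(\Refine(I,T))]\le\OPT+O(\eps)\,C(T)+\delta/4 .
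\]
\end{lem}
\begin{proof}
If a node $X$ splits, let $\ell_X=\OPT_P-\OPT$, computed in its own instance. If it returns in line~\ref{line:dense}, let $\ell_X$ be the cost of its output minus its optimum. By Lemma~\ref{lem:glue}, $\OPT_P$ equals $D$ plus the optima of the children. Induction on the recursion tree then shows that the final output costs exactly $\OPT+\sum_X\ell_X$.

Call $X$ \emph{sound} if all the estimates made in line~\ref{line:est} and in $\Stab$, at $X$ and at its ancestors, are accurate. There are $O(N^3)$ estimates in total. For large $\kappa$, all nodes are therefore sound except with probability $\delta/(4N^4)$, and that event contributes at most $\delta/4$. It remains to bound the expected sum of $\ell_X$ over sound nodes. Soundness of $X$ is decided before $X$ draws a pivot or calls $\Dense$, so we may apply Lemmata~\ref{lem:dense} and~\ref{lem:split} conditionally on the past.

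At a sound node that splits, (\ref{eq:eta}) and Lemmata~\ref{lem:stab} and~\ref{lem:glue} show that the costs passed to the children sum to at most $c_X$. Hence
\begin{equation}\label{eq:antichain}
\sum_{X\in\mathcal A}c_X\le C(T)
\end{equation}
for every set $\mathcal A$ of sound nodes of which none is an ancestor of another.

At a sound node that calls $\Dense$, (\ref{eq:eta}) gives $\beta_X\ge\eps^{12}/2$. Its expected loss is $O(\eps^{13}v_X)=O(\eps c_X)$. By (\ref{eq:antichain}), these nodes contribute $O(\eps)C(T)$.

Let $\mathcal S$ be the set of sound nodes that split. For $X\in\mathcal S$, (\ref{eq:eta}) gives $\beta_X\le\eps^{12}$ and $\eta\le\beta_X^{1/12}+2\eta_0$. By Lemmata~\ref{lem:stab} and~\ref{lem:split}, the expected loss at $X$ is $O((\beta_X^{1/12}+\eta_0)c_X)$. We bound the sum of these quantities for every outcome of the algorithm. Applying (\ref{eq:antichain}) to each level gives
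\[
\sum_{X\in\mathcal S}\eta_0c_X=O(\eta_0\log N)\,C(T)=O(\eps)\,C(T).
\]

For the other term, fix $b>0$. Let $\mathcal S_b$ consist of the nodes of $\mathcal S$ with $b<\beta_X\le2b$, and let $\mathcal A_b$ consist of its members that have no proper ancestor in $\mathcal S_b$. By Lemma~\ref{lem:volume} and (\ref{eq:antichain}),
\[
\sum_{X\in\mathcal S_b}c_X\le2b\sum_{X\in\mathcal S_b}v_X
\le O(b)\sum_{X\in\mathcal A_b}v_X
\le O(1)\sum_{X\in\mathcal A_b}c_X=O(C(T)).
\]
Summing over $b=2^{-i}\eps^{12}$, $i\ge1$, yields
\[
\sum_{X\in\mathcal S}\beta_X^{1/12}c_X\le O(C(T))\sum_{i\ge1}2^{-(i-1)/12}\eps=O(\eps)\,C(T).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $q_j$ be the expected cost after $j$ passes, so that $q_0\le N^4$. By Lemma~\ref{lem:pass}, $q_{j+1}\le\OPT+A\eps q_j+\delta/4$ for an absolute constant $A$. We may assume $A\eps\le1/2$. After $J=\lceil\log(2N^4/\delta)\rceil$ passes,
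\[
q_J\le\frac{\OPT+\delta/4}{1-A\eps}+2^{-J}N^4\le(1+2A\eps)\OPT+\delta .
\]

A node $X$ makes $m_X\poly(\log(N/\delta),\eps^{-1})$ queries. Each is answered by one query to the original oracle, after at most $O(\log N)$ random substitutions for anchors. In one pass $\sum_Xm_X=O(m\log N)$, and the query bound follows.

For the running time, moving, splitting and gluing take $O(m_X)$ operations, and $O(1)$ pivots are tried in expectation. In $\Stab$ we need not inspect every edge for every leaf. The estimate $\hat c_x(e)$ depends only on the projection of $e$ to the tree induced by the leaves sampled for $x$. After standard preprocessing for lowest common ancestors, this induced tree and a representative for each of its edges are found in time polynomial in the sample size and $\log N$. Lemma~\ref{lem:dense} accounts for the remaining work.
\end{proof}

\section{Consensus Trees, Hierarchies and Rankings}

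The additive term in Theorem~\ref{thm:main} disappears when all costs are multiples of $1/K$ for an integer $K$. Run the algorithm with parameters $\eps/20$ and $\delta=\eps/(20K)$. By Markov's inequality, with probability at least $0.9$,
\[
C(T)-\OPT<\eps\max(\OPT,1/K).
\]
If $\OPT=0$ this forces $C(T)=0$. So in all cases $C(T)\le(1+\eps)\OPT$.

\begin{cor}
MQI has a randomized $(1+\eps)$-approximation that makes $n\poly(\log n,\eps^{-1})$ queries and runs in expected time $2^{\poly(1/\eps)}\,n\polylog n$.
\end{cor}

The running time cannot be made polynomial in $1/\eps$ unless $\mathrm{NP}\subseteq\mathrm{BPP}$, since $\eps=n^{-4}$ solves MQI exactly.

Next, suppose we are given $K$ trees on $V$ and want a tree that minimizes the average quartet distance to them. Answer each query according to a uniformly random input tree. After preprocessing the trees, this takes constant time, and $C(T)$ is exactly the average distance.

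\begin{cor}
A $(1+\eps)$-approximate quartet median of $K$ binary trees on the same $n$ leaves can be found with probability $0.9$ in expected time $(K+2^{\poly(1/\eps)})\,n\polylog(nK)$.
\end{cor}

In the triplet model a query asks which two of three elements are most alike. The output is a rooted binary tree, that is, a hierarchical clustering. Its loss is the number of triples on which it contradicts the answers.

\begin{cor}
Dense rooted triplet inconsistency has a randomized $(1+\eps)$-approximation with the same query and time bounds as MQI.
\end{cor}
\begin{proof}
Add one anchor $h$ of weight $w=\lceil n^4/\delta\rceil$ to mark the root. Translate the triplet answer $ab|c$ into $ab|ch$, and give a fixed arbitrary answer on quartets without $h$. Then $C(T)/w$ exceeds the triplet loss by between $0$ and $\delta$. Theorem~\ref{thm:main} bounds the expected loss by $1+\eps$ times the optimum plus $3\delta$. The losses are integers, so we conclude by Markov's inequality as above.
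\end{proof}

Finally, two anchors of weight $w=\lceil n^4/\delta\rceil$ give ranking from pairwise preferences. Translate ``$u$ is preferred to $v$'' into $h_1u|vh_2$. The quartets that miss an anchor have total weight at most $3\delta w^2$, so their answers may be arbitrary. A ranking gives a tree with the same number of violated preferences, by hanging the elements from the path between $h_1$ and $h_2$. Conversely, a tree gives a ranking with no more violations, by listing its leaves along that path and breaking ties arbitrarily. Theorem~\ref{thm:main} thus contains a randomized form of the approximation scheme of \cite{KS}, with a query bound of the kind proven in \cite{Ailon}.

\appendix
\section{Lower Bounds on the Query Complexity}\label{app:lower}

We prove Proposition~\ref{prop:lower} by standard arguments; see \cite{EK} for the rooted case. Let the oracle answer according to a hidden tree. Then $\OPT=0$, and by Fact~\ref{fact:det} a finite ratio requires returning that very tree. We choose the hidden tree at random, so we may fix the coins of the algorithm.

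There are $(2n-5)!!$ trees on $V$, and an algorithm making $q$ queries has at most $3^q$ outputs. For a uniformly random hidden tree this gives $3^q\ge\frac23(2n-5)!!$, so $q=\Omega(n\log n)$.

For the non-adaptive bound, choose a uniformly random triple $\tau$. Take any tree, depending only on $\tau$, on $V\setminus\tau$ and one extra leaf. Replace the extra leaf by one of the three rooted trees on $\tau$, chosen uniformly. Only the quartets containing $\tau$ depend on this last choice. A fixed set of $q$ quartets contains at most $4q$ triples, so the success probability is at most $\frac13+4q/\binom n3$. Hence $q=\Omega(n^3)$.

\end{document}
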